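\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{reduction}{Reduction Theorem}
\newtheorem*{resolution}{Resolution Theorem}
\newtheorem*{working}{Working hypothesis}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cd}{cd}

\title{Non-positive immersions and coherence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wise's conjecture that a $2$--complex with non-positive immersions has coherent fundamental group. We first show that the second $L^2$--Betti number of this group vanishes. We then show that a locally indicable group of dimension two with vanishing second $L^2$--Betti number is coherent. Both steps rest on a reduction resembling the one used by Forester and Rourke to compute second homotopy groups.
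\end{abstract}

\maketitle

\section*{Introduction}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented. A connected combinatorial $2$--complex $X$ has \emph{non-positive immersions} if, for each combinatorial immersion $Y\to X$ with $Y$ compact and connected, either $\chi(Y)\le0$ or $\pi_1(Y)=1$. (Some authors require $Y$ to be contractible in the second case. That is a stronger hypothesis.)

\begin{problem}
If $X$ has non-positive immersions, is $\pi_1(X)$ coherent?
\end{problem}

Wise introduced the condition as a criterion for coherence and conjectured that the answer is yes \cite{W1,W2}. He also raised the question of whether it forces the second $L^2$--Betti number to vanish \cite{W2}. We settle both questions.

\begin{main}
Let $X$ be a $2$--complex with non-positive immersions. Then
\begin{enumerate}
\item $b_2^{(2)}(\pi_1(X))=0$,
\item $\pi_1(X)$ is coherent.
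\end{enumerate}
\end{main}

The complex $X$ need not be compact, and no hierarchy or residual property is assumed of its fundamental group.

The closest earlier result is due to Jaikin-Zapirain and Linton \cite{JL}. They proved that finitely generated subgroups of $\pi_1(X)$ have type $FP_2$, and that they are finitely presented if the group also has a suitable hierarchy. With the Magnus hierarchy this gives the coherence of one-relator groups, whose presentation complexes have non-positive immersions in the torsion-free case \cite{HW,LW1}. Part (2) was also known under uniform negative immersions \cite{LW2}, and for hyperbolic groups by combining \cite{JL} with \cite{Ge}. For virtually RFRS groups both parts follow from \cite{JL} and work of Fisher, Linton and S\'anchez-Peralta \cite{FLS}. To our knowledge both parts were open in general.

The plan of the proof resembles that of Forester and Rourke \cite{FR}. They show that certain relative presentations have no irreducible diagrams \emph{with any boundary}, and conclude that $\pi_2$ is obtained from a subcomplex by extension of scalars. They reach the general case from a root case by Klyachko's algebraic trick \cite{Kl}, which lowers complexity by rewriting over a window in an infinite cyclic cover.

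We work with coefficients in the Linnell division ring. Relative $2$--cycles take the place of diagrams. We prove that any boundary data can be enlarged, without loss of first homology, until there is no relative second homology. Hence the second $L^2$--homology is generated, after extension of scalars, by that of finitely generated subgroups with $b_1^{(2)}=0$. Non-positive immersions leave no room for second homology in such subgroups, and (1) follows. A second run of the same induction gives (2). Our root case is the trivial group, so the crash argument of \cite{Kl,FR} is not needed.

Several ingredients are borrowed. The complexity is a form of the one used by Hughes \cite{Hu} and by Dicks, Herbera and S\'anchez \cite{DHS}; see also \cite{JLo}. Half of the induction is a tower argument in the manner of Howie \cite{Ho}. Our blocks are modelled on Dunwoody's tracks \cite{Du2}. Cocycles with values in affiliated operators were studied by Peterson and Thom \cite{PT}, and the closure of a subgroup with respect to them by Jaikin-Zapirain \cite{Ja}.

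Section 1 states the induction as a Reduction Theorem, and section 2 proves it. Section 3 contains two lemmas on trees. In section 4 we prove the result on extension of scalars, and in section 5 the Main Theorem. Section 6 tests the hypotheses, and section 7 gives two further consequences.

\section{Cochains}

In sections 1--4, $\Gamma$ is a countable locally indicable group: each non-trivial finitely generated subgroup maps onto $\Z$. Chains are rational unless other coefficients are shown.

By \cite{JLo}, $\Gamma$ satisfies the strong Atiyah conjecture. We use this in the following standard form \cite{Li,Lu}. The division closure $\D$ of $\Q\Gamma$ in the algebra of affiliated operators is a division ring. For $H\le\Gamma$, let $\D_H$ be the division subring generated by $\Q H$. Then:
\begin{itemize}
\item[(D1)] the sums $\sum_{xH}x\D_H$ and $\sum_{Hx}\D_Hx$ over the cosets of $H$ are direct;
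\item[(D2)] the $L^2$--Betti number $b_n^{(2)}(H)$ is the $\D_H$--dimension of
\[\HH_n(H)=\Tor_n^{\Q H}(\D_H,\Q).\]
\end{itemize}
From now on we write $b_n$ for $b_n^{(2)}$.

Let $\Lambda\le\Gamma$, and let $\phi\colon\Lambda\to\Z$ be an epimorphism with kernel $\Lambda_0$. Choose $s$ with $\phi(s)=1$. By (D1), $\D_\Lambda$ is the Ore ring of fractions of the skew Laurent polynomial ring $\D_{\Lambda_0}[s^{\pm1}]$, so it embeds in $\D_{\Lambda_0}((s))$. Thus each $f\in\D_\Lambda$ has an expansion
\[f=\sum_{n\ge n_0}f_n,\qquad f_n\in\D_{\Lambda_0}s^n\subset\D .\]
We call the $f_n$ the \emph{terms} of $f$. Suppose that $f\in\D_S$ with $S\le\Lambda$. If $\phi(S)=0$ then $f=f_0$. Otherwise the non-zero terms of $f$ are those given by $S\to\phi(S)\cong\Z$.

\medskip\noindent\textbf{Definitions.}
Fix $L$ to be either $0$ or $\Q\Gamma$. An \emph{$H$--complex} is a connected combinatorial $2$--complex $Z$ with $H_1(Z;\Q)=0$ and a free $H$--action. A \emph{system} $(H,Z,\eta)$ consists of a subgroup $H\le\Gamma$, an $H$--complex $Z$, and a $\Q H$--linear map $\eta\colon C_1(Z)\to\D$ which sends every cycle into $L$.

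An edge $e$ is \emph{live} if $\eta(e)\neq0$, and \emph{dead} otherwise. A $2$--cell is live if its boundary path crosses a live edge. There are four ways to derive new systems.

\smallskip\emph{Translates.} For $g\in\Gamma$, replace $\eta$ by $e\mapsto\eta(e)g$.

\smallskip\emph{Blocks.} Consider the equivalence relation on live edges generated by lying on a common $2$--cell. Its classes are called \emph{blocks}. For a block $B$ with stabiliser $H_B$, let $\eta_B$ equal $\eta$ on $B$ and $0$ elsewhere. On the boundary of any $2$--cell, $\eta_B$ agrees with either $\eta$ or $0$. Since $H_1(Z;\Q)=0$, it follows that $(H_B,Z,\eta_B)$ is a system.

\smallskip\emph{Terms.} Suppose that $H\le\Lambda$, that $\eta$ takes values in $\D_\Lambda$, and that $\phi\colon\Lambda\to\Z$ is onto. Put $N=H\cap\ker\phi$ and $\eta_n(e)=\eta(e)_n$. Then
\begin{equation}\label{shift}
\eta_n(he)=h\,\eta_{n-\phi(h)}(e)\qquad(h\in H).
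\end{equation}
Since $\Q\Gamma\cap\D_\Lambda=\Q\Lambda$, each $(N,Z,\eta_n)$ is a system.

\smallskip\emph{Finite pull-backs.} Let $G\le H$ be finitely generated and let $Z'$ be a cocompact $G$--complex. Take a $G$--map from the $1$--skeleton of $Z'$ to that of $Z$, sending vertices to vertices and edges to edge paths. Composing with $\eta$ gives a system $(G,Z',\eta')$.

\begin{reduction}
Let $\mathcal P$ be a class of systems which is closed under translates. Suppose that a system $(H,Z,\eta)$ lies in $\mathcal P$ whenever one of the following holds:
\begin{enumerate}
\item $H=1$ or $\eta=0$;
\item all its blocks lie in $\mathcal P$;
\item for some $\Lambda$ and $\phi$, all its terms lie in $\mathcal P$;
\item all its finite pull-backs lie in $\mathcal P$.
\end{enumerate}
Then every system lies in $\mathcal P$.
\end{reduction}

We shall apply this with $L=0$ in section 4 and with $L=\Q\Gamma$ in section 5.

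\section{Proof of the Reduction Theorem}

Recall that finite multisets in a well-ordered set are well-ordered, in such a way that a multiset decreases when one member is replaced by finitely many smaller ones. The first lemma is in substance due to Hughes \cite{Hu,DHS}. We prove it in the form we need.

\begin{lemma}\label{complexity}
There is an ordinal-valued function $c$ on $\D$, with $c(gfh)=c(f)$ for $g,h\in\Gamma$, such that each non-zero element of $\D$ has the form $gf$ with $g\in\Gamma$ and $f$ \emph{reduced}. This means that $f\in\D_S$ for a finitely generated subgroup $S$, called a \emph{source} of $f$, and that for every epimorphism $S\to\Z$ all terms of $f$ satisfy $c(f_n)<c(f)$.
\end{lemma}

\begin{proof}
Say that $f$ is \emph{reduced over} $U\subset\D$ if $f\in\D_S$ for a finitely generated $S$ such that, for every epimorphism $S\to\Z$, all terms of $f$ lie in $U$. Put $W_0=\{0\}$. For an ordinal $\alpha>0$, let $W_\alpha$ consist of the elements $gfh$ with $g,h\in\Gamma$ and $f$ reduced over $\bigcup_{\beta<\alpha}W_\beta$. Conjugates of such an $f$ are reduced over the same set, so we may take either $g$ or $h$ to be $1$.

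The $W_\alpha$ increase, and stabilise at a set $W$ which contains every element reduced over $W$. For $f\in W$ let $c(f)$ be the least $\alpha$ with $f\in W_\alpha$. Taking $S=1$ shows that $W$ contains $\Q$ and $\Gamma$. It remains to show that $W$ is a division ring, for then $W=\D$.

Let $f$ be a finite sum of products of non-zero elements of $W$. The \emph{weight} of a product is the multiset of the values of $c$ on its factors. The weight of the sum is the multiset of the weights of its products. We show that $f\in W$ by induction on weight; the empty sum is $0$. Moving group elements to the right, and translating $f$, we may write
\[f=\sum_j f_{j1}\cdots f_{jn_j}\,g_j,\qquad g_1=1,\]
with the same weight and with each $f_{ji}$ reduced. Let $S$ be generated by the $g_j$ and by sources $S_{ji}$ of the $f_{ji}$, and let $\phi\colon S\to\Z$ be onto.

Call the $j$th product \emph{active} if some $\phi(S_{ji})\ne0$. An active product contributes finitely many products of smaller weight to each term of $f$. An inactive one contributes only itself, in degree $\phi(g_j)$. So if some product is active, every term of $f$ has an expression of smaller weight. If none is active, then some $\phi(g_j)\neq0=\phi(g_1)$, and every term is a proper subsum. By induction $f$ is reduced over $W$. Thus $W$ is a ring.

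Finally we show by induction on $c(f)$ that $f^{-1}\in W$ for $0\ne f\in W$. We may take $f$ reduced, with source $S$. For any epimorphism $S\to\Z$, the terms of $f^{-1}$ lie in the ring generated by the terms of $f$ and the inverse of the lowest non-zero one. That inverse lies in $W$ by induction. So $f^{-1}$ is reduced over $W$.
\end{proof}

\begin{proof}[Proof of the Reduction Theorem]
By (4) it is enough to treat systems with finitely many orbits of live cells. Given such a system, choose reduced elements $f_1,\dots,f_k$, with sources $S_j$, such that $\eta$ takes values in $M=\sum_j\Q\Gamma f_j$. Let $S=\langle S_1,\dots,S_k\rangle$. By (D1),
\[M=\bigoplus_{xS\in\Gamma/S}xM_0,\qquad M_0=\sum_j\Q Sf_j\subset\D_S .\]
For a live cell $\sigma$, let $X(\sigma)\subset\Gamma/S$ be the set of cosets in which the value of $\eta$ on some edge of $\sigma$ has a non-zero component. It is finite and non-empty, and $X(h\sigma)=hX(\sigma)$. Put
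\[\nu=\sum_\sigma\bigl(|X(\sigma)|-1\bigr),\]
summing over representatives of the orbits of live edges and live $2$--cells. We use induction first on the multiset $\{c(f_j)\}$ and then on $\nu$.

Passing to a block increases neither quantity. So by (1) and (2) we may assume that there is exactly one block. Then $H$ acts freely and cocompactly on the connected incidence graph of the live cells, and is therefore finitely generated. After translating $\eta$ and conjugating the $f_j$, we may assume that some $X(\sigma)$ contains the trivial coset.

Let $\Lambda$ be generated by $H$, $S$ and the cosets in the sets $X(\sigma)$. It is finitely generated, and $\eta$ takes values in $\sum_j\Q\Lambda f_j\subset\D_\Lambda$. If $\Lambda=1$ we are done by (1). Otherwise choose an epimorphism $\phi\colon\Lambda\to\Z$. By (3) it suffices to show that each term $(N,Z,\eta_n)$ lies in $\mathcal P$.

\smallskip\emph{Case 1: $\phi(S)\ne0$.} The values of $\eta_n$ lie in the $\Q\Gamma$--module generated by the terms of the $f_j$. A finite pull-back of $\eta_n$ involves only finitely many of these terms. If $\phi(S_j)=0$ then $f_j$ is its own only non-zero term. For every other $j$, and there is at least one, the terms of $f_j$ have smaller complexity. After left translation we may take the terms to be reduced. So each finite pull-back has a smaller multiset, and lies in $\mathcal P$. Now apply (4).

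\smallskip\emph{Case 2: $\phi(S)=0$.} Then $\phi$ is defined on $\Lambda/S$, and $\eta_n$ is the sum of the components of $\eta$ in the cosets of degree $n$. In particular it takes values in $M$. Let $X_n(\sigma)$ be the part of $X(\sigma)$ of degree $n$. The $N$--orbits in $H\sigma$ are indexed by the values $\phi(h)$, and $|X_n(h\sigma)|=|X_{n-\phi(h)}(\sigma)|$. So $\eta_n$ has finitely many orbits of live cells, and it has smaller $\nu$ provided $\phi$ is non-constant on some $X(\sigma)$.

Suppose that $\phi$ were constant on every $X(\sigma)$. We have $X(e)\subset X(\sigma)$ for each live edge $e$ of $\sigma$, and there is only one block. So $\phi$ would be constant on the union of all the $X(\sigma)$. This union contains $hS$ for every $h\in H$. Then $\phi$ would vanish on all the generators of $\Lambda$, a contradiction.
\end{proof}

\section{Trees}

We assume the following in this section and the next.

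\begin{working}
Every finitely generated subgroup of $\Gamma$ has type $FP_2$ over $\Q$.
\end{working}

Let $G\le\Gamma$ be finitely generated. By the hypothesis, any non-empty graph with a free cocompact $G$--action can be enlarged to a cocompact $G$--complex by adding edges and $2$--cells.

A $G$--set has \emph{finite type} if it has finitely many orbits and finitely generated stabilisers. Equivalently, it is obtained from finitely many free orbits by finitely many orbits of identifications. Finite type is therefore preserved by pushouts and coequalisers.

Given such a set $\Omega$, choose orbit representatives $\omega$, and a non-empty finite generating set for each stabiliser $G_\omega$. Let $\Delta(\Omega)$ be the graph with vertices $(g,\omega)$ and an edge from $(g,\omega)$ to $(gx,\omega)$ for each generator $x$ of $G_\omega$. Its set of components is $\Omega$.

The next lemma is well known; compare \cite{BS,Du2,JL}. All actions on trees are without inversions.

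\begin{lemma}\label{fold}
Let $G$ act on a tree $T$ with at least one edge. Let $\Omega$ be a non-empty $G$--set of finite type with a $G$--map to the vertices of $T$. Then this map factors through a combinatorial $G$--map $T'\to T$, where $T'$ is a tree whose vertex and edge sets have finite type.
\end{lemma}

\begin{proof}
Enlarge $\Delta(\Omega)$ to a cocompact $G$--complex $Z$ with the same vertices. Send each vertex to the image in $T$ of its component in $\Delta(\Omega)$. After subdividing edges, extend this to a combinatorial $G$--map $Z^1\to T$.

The boundaries of the $2$--cells and the original edges of $\Delta(\Omega)$ form finitely many orbits of paths, each with closed image in $T$. Each image reduces to a point by cancelling backtracks. Perform the corresponding folds on $Z^1$, equivariantly, and call the result $T'$. Its vertex and edge sets have finite type, and it receives a map from $\Omega$. Folds are $\pi_1$--surjective, and the boundaries of the $2$--cells have become null-homotopic. Hence $H_1(T';\Q)=0$, and $T'$ is a tree.
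\end{proof}

Now let $(H,Z,\eta)$ be a system with $\eta\neq0$. Suppose that we are given, equivariantly in the block $B$, a set $V_B$ and a map $p_B\colon Z^0\to V_B$ which takes equal values at the ends of every edge not in $B$. Put $p=(p_B)\colon Z^0\to\prod V_B$.

The edges of a block $B$, together with the closed $2$--cells containing them, form a connected subcomplex with no live edges outside $B$. So for $B'\ne B$ the map $p_{B'}$ is constant on this subcomplex. Use these constants as the remaining coordinates to embed $V_B$ in the product. Let $V$ be the union of the embedded sets $V_B$.

\begin{lemma}\label{blocktree}
The set $V$ contains $p(Z^0)$, and equals it if every $p_B$ is onto. The bipartite graph which joins each block $B$ to the points of $V_B\subset V$ is a tree.
\end{lemma}

\begin{proof}
The map $p$ is constant along dead edges, and sends both ends of an edge of $B$ into $V_B$. So $p(Z^0)\subset V$ and the graph is connected. Each value of $p_B$ is attained at an end of an edge of $B$, which gives the statement about equality.

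Suppose that $v_0,B_1,v_1,\dots,B_n,v_n=v_0$ is an embedded cycle. The $B_1$--coordinate is constant on $V_{B_i}$ for $i\ne1$, so it is the same for $v_1$ and $v_n$. But $v_0$ and $v_1$ are distinct points of $V_{B_1}$, and so differ in that coordinate.
\end{proof}

\section{Extension of scalars}

A \emph{pair} $(H,\Omega)$ is a subgroup $H\le\Gamma$ with a non-empty $H$--set $\Omega$. It is \emph{finite} if $H$ is finitely generated and $\Omega$ has finite type. A map $(G,\Omega')\to(H,\Omega)$ is an inclusion $G\le H$ together with a $G$--map $\Omega'\to\Omega$. Put
\[I\Omega=\ker(\Q\Omega\to\Q),\qquad \HH_n(H,\Omega)=\Tor^{\Q H}_{n-1}(\D_H,I\Omega).\]
By Shapiro's lemma, inducing a module from a subgroup changes its $\Tor$ groups by extension of scalars. Thus, if $K_i$ are the stabilisers of orbit representatives, there is an exact sequence
\begin{equation}\label{les}
\begin{split}
\bigoplus_i\D_H\otimes_{\D_{K_i}}\HH_2(K_i)&\to\HH_2(H)\to\HH_2(H,\Omega)\\
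&\to\bigoplus_i\D_H\otimes_{\D_{K_i}}\HH_1(K_i)\to\HH_1(H)\to\HH_1(H,\Omega).
\end{split}
\end{equation}
For a finite pair, $I\Omega$ is finitely generated and so $\HH_1(H,\Omega)$ has finite dimension. Every pair is the filtered colimit of the finite pairs which map to it, and $\HH_1$ commutes with this colimit.

The next theorem is our counterpart of the Diagram Theorem of \cite{FR}. The set $\Omega$ plays the part of the boundary.

\begin{resolution}
For every finite pair $(G,\Omega)$ there is a map to a finite pair $(G,\Omega')$ such that $\HH_2(G,\Omega')=0$ and $\HH_1(G,\Omega)\to\HH_1(G,\Omega')$ is injective.
\end{resolution}

\begin{corollary}\label{carrier}
Every finitely generated $G\le\Gamma$ has finitely generated subgroups $K_1,\dots,K_r$ with $b_1(K_i)=0$ such that $\bigoplus_i\D_G\otimes_{\D_{K_i}}\HH_2(K_i)\to\HH_2(G)$ is onto.
\end{corollary}

\begin{proof}
Take $\Omega$ to be one free orbit. Then $\HH_1(G)$ injects into $\HH_1(G,\Omega)$, and hence into $\HH_1(G,\Omega')$. Now apply \eqref{les} to $\Omega'$.
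\end{proof}

The rest of the section proves the theorem.

\subsection*{Tame sets}

A \emph{resolution} of a map $(G,\Omega)\to(H,V)$ from a finite pair is a factorisation through a finite pair $(G,\Omega')$ with $\HH_2(G,\Omega')=0$. The $H$--set $V$ is \emph{tame} if every such map has a resolution. Tameness passes to subgroups of $H$, and a single point is tame. A point of $V$ is \emph{essential} if it is fixed by a finitely generated $K\le H$ with $\HH_2(K)\ne0$.

Suppose that an orbit of a resolution $\Omega'$ misses the image of $\Omega$, and has stabiliser $K$ with $\HH_2(K)=0$. Deleting it leaves a set $\Omega''$ with $I\Omega'/I\Omega''\cong\Q[G/K]$, so $\HH_2(G,\Omega'')=0$. \emph{We always delete such orbits.} Every point of a resolution outside the image of $\Omega$ then has non-trivial stabiliser and maps to an essential point.

\begin{lemma}\label{tame}\leavevmode
\begin{itemize}
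\item[(a)] A non-empty invariant subset of a tame set is tame if it contains all the essential points.
\item[(b)] A product of two tame $H$--sets is tame.
\item[(c)] Let $H$ act on a bipartite tree with invariant vertex classes $V$ and $\mathcal B$, both non-empty. If the link $V_B$ of each $B\in\mathcal B$ is a tame $H_B$--set, then $V$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the convention just made.

(b) Given $(G,\Omega)\to(H,V_1\times V_2)$, take a resolution $\Omega\to\Omega_1\to V_1$. For each orbit representative $\omega\in\Omega_1$, the fibre of $\Omega$ over $\omega$ is a $G_\omega$--set of finite type which maps to $V_2$. Add a free orbit to it if it is empty, and take a resolution $\Theta_\omega$ over $V_2$. Let $\Omega'=\bigsqcup_\omega G\times_{G_\omega}\Theta_\omega$. The exact sequence
\[0\to\bigoplus_\omega\Ind I\Theta_\omega\to I\Omega'\to I\Omega_1\to0\]
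shows that $\Omega'$ is a resolution.

(c) Given $(G,\Omega)\to(H,V)$, take $T'$ as in Lemma \ref{fold}, with vertex classes $V'$ and $\mathcal B'$. For $b\in\mathcal B'$ let $\Theta_b$ be the set of edges at $b$. The finite pair $(G_b,\Theta_b)$ maps to some $(H_B,V_B)$. Choose resolutions $\Theta'_b$, equivariantly in $b$, and let $\Omega'$ be the pushout of
\[V'\leftarrow\bigsqcup_b\Theta_b\to\bigsqcup_b\Theta_b'.\]
It has finite type, and $\Omega\to V$ factors through it. The module $\Q\Omega'$ is the pushout of $\Q V'\leftarrow\bigoplus I\Theta_b\to\bigoplus I\Theta'_b$. Since $T'$ is a tree, $\bigoplus I\Theta_b$ maps isomorphically to $IV'$. Hence $I\Omega'\cong\bigoplus I\Theta_b'$, and $\HH_2(G,\Omega')=0$.
\end{proof}

The next lemma is the place where windows in a cyclic cover are used.

\begin{lemma}\label{cyclic}
Let $N$ be normal in $H$ with $H/N\cong\Z$. An $H$--set $V$ which is tame as an $N$--set is tame.
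\end{lemma}

\begin{proof}
Consider a map to $V$ from a finite pair $(G,\Omega)$. We may assume that $G\not\le N$, and then that $H=G=N\rtimes\langle t\rangle$.

\smallskip\emph{Preparing $\Omega$.} Call a map of $G$--sets \emph{lean} if its image contains all the free orbits of the target. A lean map is onto on $\HH_1$, because $\D_G\otimes_{\Q G}\Q[G/K]=0$ for $K\ne1$.

The kernel of $\HH_1(G,\Omega)\to\HH_1(G,V)$ dies in some $G$--set of finite type between $\Omega$ and $V$. It still dies after we delete the free orbits outside the image of $\Omega$, since these contribute a free summand. Replacing $\Omega$ by the resulting set, we may assume that $\HH_1(G,\Omega)$ injects into $\HH_1(G,V)$. Let $a$ be its dimension.

\smallskip\emph{Windows in $G$} (compare \cite{BS}). Write $G=F/J$, with $F$ free on $t$ and a finite set $\Sigma\subset N$. Finitely many relators generate the $\Q G$--module $H_1(J;\Q)$. After conjugation they are words in the $t^i\Sigma t^{-i}$ with $0\le i\le r$, for some $r$. For $m\ge0$ put
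\[N_m=\langle t^i\Sigma t^{-i}: 0\le i\le r+m\rangle .\]
Define $\alpha,\beta\colon G/N_m\to G/N_{m+1}$ by $\alpha(gN_m)=gN_{m+1}$ and $\beta(gN_m)=gt^{-1}N_{m+1}$. Then $\alpha\beta=\beta\alpha$. These maps are the incidence maps of a graph $T_m$, with edges $G/N_m$ and vertices $G/N_{m+1}$.

We claim that $T_m$ is a tree. The map $F\to G$ factors through a surjection onto the HNN extension of $N_{m+1}$ which conjugates $N_m$ to $tN_mt^{-1}$. The chosen relators hold in this extension, so the kernel of its map to $G$ has trivial first rational homology. That kernel acts freely on the Bass--Serre tree, so it is free, and hence trivial. This proves the claim.

\smallskip\emph{Windows in $V$.} We construct non-empty $G$--sets $X_m$ of finite type with maps to $V\times G/N_m$. They come with maps $\alpha,\beta\colon X_m\to X_{m+1}$ over $V$, covering the maps of the same names above. Write $\Theta_m$ for the fibre of $X_m$ over the trivial coset, so that $X_m=G\times_{N_m}\Theta_m$.

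To begin, subdivide $\Delta(\Omega)$ so that it has a combinatorial $G$--map to $T_0$. Let $X_0$ and $X_1$ be its sets of edges and vertices, mapping to $V$ through $\Omega$.

For $m\ge1$, form the pushout of $X_m\xleftarrow{\beta}X_{m-1}\xrightarrow{\alpha}X_m$. It maps to $V\times G/N_{m+1}$, using $\alpha$ on the first copy of $X_m$ and $\beta$ on the second. Its fibre over the trivial coset is an $N_{m+1}$--set of finite type. Let $\Theta_{m+1}$ be a resolution of this fibre over $V$. This defines $X_{m+1}$, and the two copies of $X_m$ give maps $\alpha,\beta$ with $\alpha\beta=\beta\alpha$.

Let $\Omega_m$ be the coequaliser of $X_m\rightrightarrows X_{m+1}$. It has finite type, $\Omega_0=\Omega$, and $\alpha$ induces lean maps $\Omega_{m-1}\to\Omega_m$ over $V$. So $\dim\HH_1(G,\Omega_m)\le a$. We show that some $\Omega_m$ is a resolution.

\smallskip\emph{The count.} Put $a_m=\dim\HH_1(N_m,\Theta_m)$. Apply the snake lemma to $\alpha-\beta$ and the sequences
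\[0\to\Ind I\Theta_m\to\Q X_m\to\Q[G/N_m]\to0.\]
Since $T_m$ is a tree, we obtain an exact sequence
\begin{equation}\label{snake}
\Ind I\Theta_m\to\Ind I\Theta_{m+1}\to I\Omega_m\to0 .
\end{equation}
For $m\geq1$ the middle module has vanishing $\Tor_1$. Therefore
\begin{equation}\label{count}
\dim\HH_2(G,\Omega_m)\le a_m-a_{m+1}+a .
\end{equation}

By \eqref{snake} with $m=0$, the image of $I\Theta_1$ in $\HH_1(G,V)$ contains elements $x_1,\dots,x_a$ which are independent over $\D_G$. The image of $\Theta_{m+1}$ in $V$ contains both the image of $\Theta_m$ and its translate by $t$. So the image of $I\Theta_m$ contains the $t^ix_j$ with $0\le i<m$. These are independent over $\D_N$ by (D1). Hence $a_m\ge am$ for all $m\ge1$. It follows that $a_{m+1}-a_m\ge a$ for some $m\geq1$, and then $\HH_2(G,\Omega_m)=0$ by \eqref{count}.
\end{proof}

\subsection*{Tame cocycles}

A \emph{cocycle} on a pair $(H,\Omega)$ is a $\Q H$--linear map $d$ from $I\Omega$ to a $\D_H$--vector space $E$. We write $\ker d$ for the kernel of the induced map $\HH_1(H,\Omega)\to E$. Cocycles pull back along maps of pairs, by restricting scalars in $E$.

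A cocycle determines an affine space $A(d)$ over $E$, on which each $h\in H$ acts with linear part $h$. There is an $H$--map $p\colon\Omega\to A(d)$ with $p(\omega)-p(\omega')=d(\omega-\omega')$. If $h\ne1$ then $1-h$ is invertible. So $h$ has exactly one fixed point, and it lies in the affine span of $p(\Omega)$.

Let $V(d)$ consist of $p(\Omega)$ and the essential points of $A(d)$. Up to isomorphism it depends only on $\ker d$. We call $d$ \emph{tame} if $V(d)$ is tame.

\begin{lemma}\label{cocycle}\leavevmode
\begin{itemize}
\item[(a)] If some tame invariant subset of $A(d)$ contains $p(\Omega)$, then $d$ is tame.
\item[(b)] Pull-backs of tame cocycles are tame. A cocycle is tame if all its pull-backs to finite pairs are tame.
\item[(c)] For any family of tame cocycles $d_i$ on $(H,\Omega)$, the product cocycle $(d_i)$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $V$ be the subset, and let $v\in A(d)$ be fixed by a finitely generated $K$ with $\HH_2(K)\ne0$. Resolve a map from a free $K$--orbit to $V$. By \eqref{les}, some point of the resolution has non-trivial stabiliser. Its image must be $v$, so $v\in V$. Thus $V(d)\subset V$, and Lemma \ref{tame}(a) applies.

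(b) The first statement follows from (a). For the second, a map from a finite pair to $V(d)$ is determined by finitely many points. Each lies in $p(\Omega)$ or is essential for a finitely generated subgroup. So the map factors through $V(d')$ for some pull-back $d'$ to a finite pair.

(c) By (b) we may assume that the pair is finite. Then $\bigcap\ker d_i$ is the intersection of finitely many of the kernels, so we may assume that the family is finite. Now $\prod V(d_i)$ is tame by Lemma \ref{tame}(b), and (a) applies.
\end{proof}

By (c) there is a smallest kernel $R(H,\Omega)\subset\HH_1(H,\Omega)$ of a tame cocycle. By (b), maps of pairs carry these subspaces into one another. Call a cocycle \emph{good} if it kills $R(H,\Omega)$, that is, if it is a linear image of a tame cocycle. Pull-backs of good cocycles are good.

\begin{lemma}\label{local}
A cocycle is good if all its pull-backs to finite pairs are good.
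\end{lemma}

\begin{proof}
Let $R'\subset\HH_1(H,\Omega)$ be the union of the images of the $R(G,\Omega')$, over all finite pairs mapping to $(H,\Omega)$. It is a subspace, and the given cocycle kills it. So it suffices to show that the cocycle $u$ with kernel $R'$ is tame.

Pull $u$ back to a finite pair. Its kernel there is the directed union of the preimages of the subspaces $R$ of later finite pairs. By finite dimension it equals one of these preimages. So the pull-back has the same kernel as the pull-back of a tame cocycle. Both parts of Lemma \ref{cocycle}(b) now show that $u$ is tame.
\end{proof}

\begin{proof}[Proof of the Resolution Theorem]
Take $L=0$. For a system $(H,Z,\eta)$, let $\Omega_\eta$ be the set of components of the graph formed by all the vertices and the dead edges. Cocycles on $(H,\Omega_\eta)$ are the same as $\Q H$--linear maps on $C_1(Z)$ which kill cycles and dead edges. Let $\mathcal P$ be the class of systems for which $\eta$ is a good cocycle on $(H,\Omega_\eta)$. Translation does not change $\ker\eta$. We check the four conditions of the Reduction Theorem.

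\smallskip(1) The zero cocycle is good, and for the trivial group every set is tame.

\smallskip(2) We may assume that $\eta\ne0$. For a representative $B$ of each orbit of blocks, write $\eta_B=\lambda_Bu_B$. Here $u_B$ is a tame cocycle for $H_B$ which vanishes off $B$ and takes values in a space $E_B$, and $\lambda_B$ is $\D_{H_B}$--linear. Put
\[E=\bigoplus_B\D_H\otimes_{\D_{H_B}}E_B,\]
summing over the representatives. By (D1), $E$ contains the direct sum, over all blocks, of the translates $E_{hB}=h\otimes E_B$. Translate the $u_B$ likewise, and let $u$ be their sum over all blocks. This is a cocycle on $(H,\Omega_\eta)$, and $\eta$ is a linear image of it.

Apply Lemma \ref{blocktree} with $V_B=V(u_B)$. The resulting set $V$ is tame by Lemma \ref{tame}(c). Any two of its points differ in finitely many coordinates, so it embeds equivariantly in $A(u)$, with image containing $p(\Omega_\eta)$. By Lemma \ref{cocycle}(a), $u$ is tame. So $\eta$ is good.

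\smallskip(3) An edge which is dead for $\eta$ is dead for each $\eta_n$. If $\phi(H)=0$, then the maps $f\mapsto f_n$ are $\D_H$--linear. So $\ker\eta=\bigcap\ker\eta_n$ on $(H,\Omega_\eta)$, and $\eta$ is good.

Otherwise write $H=N\rtimes\langle t\rangle$ with $\phi(t)=q>0$. For $0\le n<q$ write $\eta_n=\lambda_nu_n$, where $u_n$ is a tame cocycle for $N$ vanishing on the dead edges of $\eta_n$. We may take the $\D_N$--linear map $\lambda_n$ to have values in $\D_{\Lambda_0}s^n$. Let $u=(u_0,\dots,u_{q-1})$, with values in $E$, and put
\[\widehat u(e)=\sum_{i\in\Z}t^i\otimes u(t^{-i}e).\]
By \eqref{shift} the summands vanish for $i\ll0$. Series of this kind form a vector space over $\D_N((t))$, and hence over $\D_H$. Thus $\widehat u$ is a cocycle on $(H,\Omega_\eta)$. The map
\[\sum_it^i\otimes(x_{i,0},\dots,x_{i,q-1})\longmapsto\sum_{i,n}t^i\lambda_n(x_{i,n})\in\D_{\Lambda_0}((s))\]
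is $\D_N((t))$--linear, and by \eqref{shift} it takes $\widehat u$ to $\eta$.

It remains to show that $\widehat u$ is tame. As a cocycle for $N$, it has the same kernel as the product of the conjugates of $u$ by the powers of $t$. So it is tame for $N$, by Lemma \ref{cocycle}(b,c). The set $V(\widehat u)$, formed with respect to $N$, is $H$--invariant because $N$ is normal. By Lemma \ref{cyclic} it is a tame $H$--set. By Lemma \ref{cocycle}(a), $\widehat u$ is tame for $H$.

\smallskip(4) Let $(G,\Omega)\to(H,\Omega_\eta)$ be a map from a finite pair. Enlarge $\Delta(\Omega)$ to a cocompact $G$--complex $Z'$. Map its $1$--skeleton to $Z$ so that each component of $\Delta(\Omega)$ goes into the corresponding dead component. The resulting finite pull-back $\eta'$ is good, by assumption, and $\Delta(\Omega)$ is dead for it. The pull-backs of $\eta$ and $\eta'$ to $(G,\Omega)$ coincide, so this cocycle is good. Now apply Lemma \ref{local}.

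\smallskip Thus every system lies in $\mathcal P$. Let $(G,\Omega)$ be a finite pair, and enlarge $\Delta(\Omega)$ to a $G$--complex with the same vertices. Any cocycle $I\Omega\to\D_G$ defines a system on this complex for which $\Delta(\Omega)$ is dead, so the cocycle is good. These cocycles separate the points of $\HH_1(G,\Omega)$, and hence $R(G,\Omega)=0$.

So the universal cocycle $u\colon I\Omega\to\HH_1(G,\Omega)$ is tame. Take a resolution $\Omega\to\Omega'\to V(u)$. Then $\HH_2(G,\Omega')=0$. Moreover $u$ factors through $I\Omega'$, so $\HH_1(G,\Omega)\to\HH_1(G,\Omega')$ is injective.
\end{proof}

\section{Proof of the Main Theorem}

We first record what non-positive immersions say about the group. This is essentially contained in \cite{W1,JL}.

\begin{lemma}\label{npi}
Let $X$ have non-positive immersions, with $\pi_1(X)\ne1$. Then $\pi_1(X)$ is locally indicable, $X$ is aspherical, and $b_2(H)\le b_1(H)$ for every finitely generated $H\le\pi_1(X)$.
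\end{lemma}

\begin{proof}
Let $H\ne1$ be finitely generated, with covering space $X_H$. Let $k$ be a division ring with a homomorphism $\Q H\to k$, and let $U\subset H_2(X_H;k)$ have finite dimension. Choose a compact connected $\pi_1$--surjective subcomplex $Y_0\subset X_H$ which carries $U$.

The kernel of $H_1(Y_0;k)\to H_1(X_H;k)$ is spanned by finitely many loops which are null-homotopic in $X_H$. Attach van Kampen diagrams along them and fold, to obtain an immersion $Y\to X_H$ with $Y$ compact and $Y_0\to Y$ $\pi_1$--surjective. Then $H_1(Y;k)\cong H_1(H;k)$, and the image of $H_2(Y;k)$ contains $U$. Since $\pi_1(Y)\ne1$ we have $\chi(Y)\le0$, so
\[\dim H_0(H;k)+\dim U\le\dim H_1(H;k).\]

Taking $k=\Q$ gives local indicability. Taking $k=\D_H$ then gives
\[\dim H_2(X_H;\D_H)\le b_1(H).\]
For $H$ infinite cyclic, the left side is the rank of the torsion-free $\Z H$--module $H_2(\widetilde X;\Z)$, and the right side is $0$. So $X$ is aspherical. For general $H$ the left side is therefore $b_2(H)$.
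\end{proof}

\begin{theorem}\label{algebraic}
Let $\Gamma$ be a finitely generated locally indicable group with $\cd_\Q\Gamma\le2$. Suppose that $b_2(H)\le b_1(H)$ for every finitely generated $H\le\Gamma$. Then $b_2(\Gamma)=0$, and $\Gamma$ is finitely presented.
\end{theorem}

The Main Theorem follows by applying this to each finitely generated subgroup of $\pi_1(X)$. For part (1) we also use the fact that the vanishing of $b_2$ passes to directed unions \cite[Chapter 6]{Lu}.

\begin{proof}
We begin by checking the working hypothesis, following \cite{JL}. Let $H\le\Gamma$ have $n$ generators, and let $P$ be the module of cycles of its Cayley graph. Then $P$ is a summand of a free $\Q H$--module, and
\[\dim\,(\D_H\otimes_{\Q H} P)\le n+b_2(H)<\infty .\]
So the elements of $P$ involve only finitely many coordinates of the free module. Thus $P$ is a summand of a finitely generated module, and $H$ has type $FP_2$ over $\Q$.

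Now apply Corollary \ref{carrier} to $\Gamma$. The subgroups $K_i$ satisfy $b_2(K_i)\le b_1(K_i)=0$. Hence $b_2(\Gamma)=0$.

\smallskip Call a subgroup \emph{bad} if it is finitely generated but not finitely presented. By Lemma \ref{fold}, a bad group acting on a tree splits as a finite graph of finitely generated groups, each of which fixes a vertex of that tree. The vertex groups cannot all be finitely presented. Therefore:
\begin{itemize}
\item[$(*)$] a bad group acting on a tree has a bad subgroup which fixes a vertex.
\end{itemize}

Take $L=\Q\Gamma$. For a system $(H,Z,\eta)$, the sequence $C_1(Z)\to C_0(Z)\to\Q$ begins a free resolution. So the restriction of $\eta$ to the cycles defines a class $[\eta]\in H^2(H;\Q\Gamma)$. Fix a vertex $z$, and choose paths $\gamma_h$ from $z$ to $hz$. Up to sign, $[\eta]$ is the image under the connecting map of the class of the crossed homomorphism
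\[\overline\eta\colon H\to\D/\Q\Gamma,\qquad h\mapsto\eta(\gamma_h).\]
Let $\mathcal P$ be the class of systems such that every bad subgroup of $H$ contains a bad subgroup on which $[\eta]$ vanishes. It is closed under translates. Condition (1) of the Reduction Theorem is clear. Condition (4) holds because each bad $K\le H$ carries a finite pull-back, whose class is the restriction of $[\eta]$ to $K$.

For (2), assume that $\eta\ne0$. Declare two vertices to be $B$--equivalent if $\eta_B$ takes a path between them into $\Q\Gamma$. Let $V_B$ be the set of classes, and form the tree of Lemma \ref{blocktree}. By $(*)$ we need only consider a bad group $K$ which fixes a block $B$ or a point $p(z)$.

If $K$ fixes $B$, choose $z$ and the paths $\gamma_h$, $h\in K$, in the connected subcomplex formed by $B$ and its $2$--cells. There $\eta=\eta_B$. So $[\eta]=[\eta_B]$ on $K$, and the assumption on the block applies. If $K$ fixes $p(z)$, then $\eta_B(\gamma_h)\in\Q\Gamma$ for all blocks $B$ and all $h\in K$. Summing over $B$ shows that $\overline\eta$ vanishes on $K$, and hence so does $[\eta]$.

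For (3), let $H$ act on a line through $\phi$. By $(*)$ we need only consider a bad $K\le N$. Take a finite pull-back to $K$. Its cycles are finitely generated over $\Q K$, and $\eta$ takes them into $\Q\Lambda$, so only finitely many degrees occur in these values. On $K$, therefore, $[\eta]$ is a finite sum of classes $[\eta_n]$. Passing to bad subgroups finitely many times kills each of them.

\smallskip So every system lies in $\mathcal P$. Let $Z$ be a cocompact $\Gamma$--complex, and $P$ its module of $1$--cycles. Since $P$ is finitely generated and projective, there is a split injection $\iota\colon P\to(\Q\Gamma)^r$. Since $b_2(\Gamma)=0$, the map $\D\otimes P\to\D\otimes C_1(Z)$ is injective. So the coordinates of $\iota$ extend to $\Q\Gamma$--linear maps $\eta^1,\dots,\eta^r\colon C_1(Z)\to\D$, and each of these is a system.

Suppose that $\Gamma$ is bad. Then it has a bad subgroup $K$ on which all the $[\eta^j]$ vanish. This means that $\iota$ extends to a $\Q K$--linear map $C_1(Z)\to(\Q\Gamma)^r$. Hence $P$ is a $\Q K$--summand of $C_1(Z)$, and
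\[0\to C_1(Z)/P\to C_0(Z)\to\Q\to0\]
is a projective resolution over $\Q K$. By Dunwoody's theorem \cite{Du1}, a torsion-free group with $\cd_\Q\le1$ is free. So $K$ is a free group of finite rank, which is not bad. This contradiction completes the proof.
\end{proof}

\section{Counterexamples}

Two familiar groups mark the limits of Theorem \ref{algebraic}. Both contain the incoherent group $F_2\times F_2$.

\medskip\noindent\textbf{First Example.}
The group $(F_2\times F_2)*\Z$ is locally indicable, and has a compact aspherical $2$--complex with Euler characteristic $0$. It has $b_1=b_2=1$. So both conclusions fail if the inequality $b_2\le b_1$ is imposed only on the whole group.

\medskip\noindent\textbf{Second Example.}
The group $F_2\times F_2\times\Z$ is locally indicable, and all its $L^2$--Betti numbers vanish. So the passage from $b_2=0$ to coherence, stated separately in Corollary \ref{l2coherent} below, fails in dimension three.

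\medskip\noindent\textbf{Limits to the method.}
Local indicability provides the division ring $\D$, and it provides the map $\phi$ at every step of the induction. The argument therefore says nothing about complexes for which one assumes only that $\chi(Y)\le1$ for all compact connected immersed $Y$. Also the induction is transfinite, and gives no bound on the size of a presentation for a subgroup.

\section{Further results}

The second half of the proof does not need the group to come from a complex with non-positive immersions.

\begin{corollary}\label{l2coherent}
A countable locally indicable group $G$ with $\cd_\Q G\le2$ and $b_2(G)=0$ is coherent.
\end{corollary}

\begin{proof}
Let $H\le G$. By (D1), $\D_H\otimes_{\Q H}\Q G$ embeds in $\D_G$. Since $\Tor_3^{\Q G}(-,\Q)=0$, Shapiro's lemma shows that $\HH_2(H)$ embeds in $\HH_2(G)=0$. So Theorem \ref{algebraic} applies to every finitely generated subgroup of $G$.
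\end{proof}

The Resolution Theorem also gives information in degree one, with no restriction on dimension. A finitely generated subgroup $H\le G$ is \emph{$L^2$--independent} if $\D_G\otimes_{\D_H}\HH_1(H)\to\HH_1(G)$ is injective. It is \emph{$L^2$--compressed} if $b_1(H)\le b_1(K)$ for every finitely generated $K$ between $H$ and $G$. Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta ask whether compressed subgroups are independent \cite[Problem 2]{JKS}. They prove this for torsion-free virtually free-by-cyclic groups, extending the case of free groups \cite{Ja}.

\begin{corollary}
Let $G$ be a finitely generated locally indicable group whose finitely generated subgroups have type $FP_2$ over $\Q$. Then every $L^2$--compressed subgroup of $G$ is $L^2$--independent.
\end{corollary}

\begin{proof}
Apply the Resolution Theorem to $\Omega=G/H$. Let $K\ge H$ be the stabiliser of the image in $\Omega'$ of the trivial coset. The maps from $\HH_1(G)$ to $\HH_1(G,\Omega)$ and to $\HH_1(G,\Omega')$ have the same kernel. By \eqref{les}, this kernel is the image of $\D_G\otimes\HH_1(H)$, and $\D_G\otimes\HH_1(K)$ injects into it. So that image has dimension at least $b_1(K)\ge b_1(H)$.
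\end{proof}

\end{document}
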